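# Tournament isomorphism in time $n^{O((\log n)^{3/4})}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that computes all isomorphisms between two $n$-vertex tournaments in time $n^{O((\log n)^{3/4})}$. The best previous bound was $n^{O(\log n)}$, due to Babai and Luks (1983).

## 1. Introduction

Since Babai's quasipolynomial algorithm [1], two special cases have been regarded as the prime obstacles to solving graph isomorphism in time $n^{o(\log n)}$: groups given by multiplication tables, and tournaments.

For groups, the barrier has fallen. Sun [15] broke it for $p$-groups of class 2 and exponent $p$, with time $n^{O((\log n)^{5/6})}$. Ivanyos, Mendoza, Qiao, Sun and Zhang [8] improved this to $n^{\tilde O(\sqrt{\log n})}$. Qiao and Zhang have recently given a polynomial-time algorithm for all groups (see the account in [18]). For general graphs, a recent preprint [19] reaches $n^{O(\log n)}$.

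For tournaments, the $n^{O(\log n)}$ algorithm of Babai and Luks [2] has remained the best known; see [20]. Faster algorithms were known only for restricted classes, such as bounded twin width [7] or bounded VC dimension [20]. We break the barrier for all tournaments.

**Theorem 1.** There is a deterministic algorithm that decides isomorphism of two $n$-vertex tournaments in time $n^{O((\log n)^{3/4})}$. If they are isomorphic, it returns an isomorphism and generators of the automorphism group.

The result is asymptotic, and we have not optimized constants. It does not improve the bound for general graphs.

**Method.** Babai and Luks individualize one vertex to halve the size of the subproblems. We show that, for $L\approx(\log n)^{1/4}$, individualizing $O(L)$ vertices reduces the size by a factor $2^{L^2}$.

Suppose this fails. A moment inequality then shows that the relations found by refinement are quasirandom (§5). Consequently, after individualizing a few vertices, selected classes of pairs stop splitting (§6). There are now two cases. If some vertex is determined by a few others, we can extrapolate the orientation of a pair to the diagonal, which contradicts antisymmetry (§7). Otherwise, square-root fluctuations in counts split the pairs after all (§8).

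**Sources of ideas.** We build on Weisfeiler–Leman refinement [16] and Luks's method [9]. Splitting small classes by group theory rather than by branching goes back to Ponomarenko and was developed in [11, 7]. Our notions of closure and independence are modelled on the model theory of finite structures [5]. Lemma 7 uses path counting as in [3]. Lemma 10 extends the idea behind Sidelnikov's moment inequality [14], and §7 is in the spirit of self-correction [4]. The only substantial results used without proof are the odd order theorem [6] and Fact 5.

## 2. The refinement procedure

Let $T$ be a tournament on a set $V$ of $n$ vertices, where $n$ exceeds a large absolute constant. Put $A(x,y)=1$ if $x\to y$, $A(x,y)=-1$ if $y\to x$, and $A(x,x)=0$. Logarithms are binary. Set
$$L=\lfloor(\log n)^{1/4}/12\rfloor,\qquad R=2^{L^2},\qquad D=n/R,\qquad K=2000L .$$
Note that $R=n^{o(1)}$.

A *base* is a set $B\subseteq V$ with $|B|\le K$. For a tuple $a$, we write $Ba$ for $B$ together with the entries of $a$. Statements about $Ba$ assume that $|B|$ plus the length of $a$ is at most $K$. Juxtaposition of tuples means concatenation.

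For all bases $B$ simultaneously, we compute an equivalence relation $\sim_B$ on vertex tuples of length at most 60. Its classes are the *classes over $B$*, and $[z]_B$ is the class of $z$. Initially, tuples are equivalent when they have the same length.

Call a current class $E$ of pairs *splitting* if the undirected graph formed by $E$, on the vertices occurring in $E$, has between 2 and $D$ components, all of odd size. The *record* of a tuple $z$ over $B$ consists of the following current data.

1. The class of $z$ over each $B'\subseteq B$.
2. For each index sequence, the class over $B$ of $(z_{i_1},\dots,z_{i_s})$. Also, for each class $Q$ over $B$, the number of vertices $v$ with $zv\in Q$.
3. The values $A(z_i,z_j)$, and which entries of $z$ equal which elements of $B$. Also, for each decomposition $z=auu'$ into tuples with $u,u'$ of equal length, whether $u\sim_{Ba}u'$.
4. If $z$ is a single vertex: for each splitting class over $B$, the component containing $z$, if any.

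A round replaces every $\sim_B$ by equality of records. We stop when nothing changes. This takes time $n^{O(L)}$. No choices are made, so every round commutes with isomorphisms.

From now on $\sim_B$ denotes the final relation, unless we refer to a round. A function or relation on tuples is *definable over $B$* if it is constant on classes over $B$. The *closure* of $B$ is
$$\operatorname{cl}(B)=\{v\in V:[v]_B=\{v\}\}.$$
A set of vertices is *large* if it has more than $D$ elements.

**Lemma 2.**

(a) The matrix $A$, equality, the singletons of $B$, and everything definable over a subset of $B$ are definable over $B$. Within 60 variables, definability over $B$ is preserved by pointwise operations, by permuting, identifying or adding variables, by summing or quantifying over a variable, and by substituting elements of $\operatorname{cl}(B)$.

(b) The relation $u\sim_{Ba}u'$ in $(a,u,u')$ is definable over $B$. Hence so is $v\in\operatorname{cl}(Ba)$.

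(c) The parts of a definable equivalence relation on a vertex class all have the same odd size.

(d) If $P$ is a vertex class and $E\subseteq P\times P$ is a class, both over $B$, then $(P,E)$ is connected or has more than $D$ components. Every vertex class is a singleton or large. Thus every set of at most $D$ vertices that is definable over $B$ lies in $\operatorname{cl}(B)$.

*Proof.* Parts (a) and (b) express stability under items 1–3. To substitute $v\in\operatorname{cl}(B)$, multiply by the indicator of $\{v\}$ and sum.

For (c), the size of the part of $v$ and the outdegree of $v$ inside it are definable, hence constant. A regular tournament has odd order.

For (d), connectivity is definable by taking matrix powers. The components are therefore odd, and stability under item 4 gives the first claim. The second is the case where $E$ is the diagonal of $P$. ∎

We often use two consequences. If $z\sim_Bz'$, then $z$ and $z'$ have equally many extensions in each class over $B$. If $B\subseteq B'$, $z\sim_{B'}z'$, and the entries of $w$ lie in $\operatorname{cl}(B')$, then $wz\sim_Bwz'$.

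Let $P$ be a vertex class over $B$. A subspace of $\mathbb R^P$ is *definable* if its orthogonal projection matrix is. The eigenspaces and the range of a definable symmetric matrix are definable, because their projections are polynomials in that matrix. A definable subspace is *$F$-small* if it contains the all-ones vector $\mathbf 1$ and has dimension between 2 and $F$.

**Lemma 3.** Suppose no definable equivalence relation on $P$ has between 2 and $F$ parts. If $\mathbb R^P$ has an $F$-small subspace, then it has a definable subspace of dimension in $(F,F^2]$.

*Proof.* Let $U$ be $F$-small, with projection $M$. The span $U^2\supseteq U$ of pointwise products of pairs of vectors in $U$ is the range of the entrywise square of $M$. So $U^2$ is definable, and has dimension at most $F^2$.

If $U^2=U$, then $U$ is the algebra of functions constant on the parts of a partition with $\dim U$ parts. This partition is defined by $M(x,y)\ne0$, contrary to assumption. So the dimension grows. Repeat until it exceeds $F$. ∎

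Our main combinatorial result is the following.

**Theorem 4.** Suppose $V$ is a single class over $\emptyset$, and every off-diagonal class of pairs over $\emptyset$ has outdegree greater than $D$. Then $\operatorname{cl}(B)=V$ for some base $B$.

## 3. Theorem 4 implies Theorem 1

A *solvable coset* is a set $\varphi\circ G$ of bijections $X\to X'$, where $G\le\operatorname{Sym}(X)$ is solvable and given by generators. We also allow the empty set. Automorphism groups of tournaments have odd order. By [6], the isomorphisms between two tournaments therefore form a solvable coset. A *string* on $X$ is a function from $X$ to an alphabet.

**Fact 5** (Luks [9], Miller [10], with the bounds of Pálfy [12] and Wolf [17]; see also [7, 13]). Given a solvable coset of bijections $X\to X'$ and sets $S,S'$ of strings on $X,X'$, one can compute in polynomial time the subcoset taking $S$ to $S'$.

This is hypergraph isomorphism under a solvable group. Applied to $V\times V$, it extracts the tournament isomorphisms from any solvable coset. So it suffices to find a solvable coset containing the isomorphisms sought.

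Disjoint vertex sets of odd size carry a *quotient tournament*, in which each pair of sets is oriented by majority.

We also use a *gluing* operation. Suppose we have a solvable coset of bijections between two index sets, with a tournament attached to some of the indices.

- Recursively compare all attached tournaments of equal size, one from each side.
- Using Fact 5, keep the bijections that match their isomorphism types.
- Extend these bijections in all ways by isomorphisms of the attached tournaments.

The result is a solvable coset, since the new kernel is a direct product of solvable groups. Its group is generated by these factors and by lifts of the old generators.

The algorithm solves inputs of bounded size directly. Otherwise it refines both $T$ and $T'$. It rejects if they need different numbers of rounds or fall into different cases below.

**Case 1: some base has closure $V$.** Fix such a base, ordered as $B=(b_1,\dots,b_s)$. For each ordered base $B'$ of $T'$ of the same size with closure $V'$, we compute the isomorphisms taking $B$ to $B'$. The answer is their union.

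Associate with $(T,B)$ the following layers, for every round $i$.

- $C_i$ consists of the pairs $(I,Q)$, where $I\subseteq\{1,\dots,s\}$ and $Q$ is a class over $\{b_j:j\in I\}$ after round $i$.
- $N_i$ consists of the triples $(I,E,W)$, where $(I,E)\in C_{i-1}$, the class $E$ is splitting, and $W$ is one of its components.

Do the same for $(T',B')$. Process the layers in the order $C_0,N_1,C_1,\dots$. We maintain a solvable coset of bijections on the layers processed so far, containing every bijection induced by an isomorphism $(T,B)\to(T',B')$. On $C_0$ there is just one candidate.

To add $N_i$, use gluing. Attach to each splitting class the quotient tournament of its components, which has at most $D$ vertices.

To add $C_i$, encode each of its elements by $I$ and its record. Items 1, 2 and 4 of the record assign labels to elements of earlier layers. The set $I$, the tuple length and item 3 are preserved literally by isomorphisms $(T,B)\to(T',B')$; write them at an extra fixed position. The elements of $C_i$ thus become distinct strings on the earlier layers. Apply Fact 5 to these two sets of strings. Each surviving bijection extends uniquely to $C_i$.

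The last layer contains all vertices as singleton classes over $B$. This gives the required solvable coset of bijections $V\to V'$. In total, Case 1 takes time $n^{O(L)}$, plus $n^{O(L)}$ recursive calls of size at most $D$.

**Case 2: no base has closure $V$.** We find an isomorphism-invariant partition of $V$ into at least two odd parts, not all singletons. If there are several vertex classes over $\emptyset$, use them.

Otherwise, let $E_0$ be the union of the off-diagonal classes over $\emptyset$ of outdegree at most $D$. It is nonempty by Theorem 4. Its indegrees equal its outdegrees, so its components are strongly connected. By Lemma 2(d), $\operatorname{cl}(\{v\})$ is closed under taking $E_0$-outneighbours. Since $\operatorname{cl}(\{v\})\neq V$, the graph $E_0$ is disconnected. Use its components, which are odd by Lemma 2(c).

Reject if the part sizes for $T$ and $T'$ differ. Otherwise, recursively compare the quotient tournaments, glue in the parts, and apply Fact 5.

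**Running time.** Let $\alpha=C(\log n)^{3/4}$, with $C$ a large constant. We prove the bound $n^\alpha$ by induction, so that a recursive call of size $s<n$ costs at most $s^\alpha$.

Case 1 costs at most $n^{O(L)}D^\alpha=n^\alpha\,2^{O(L\log n)-\alpha L^2}\le n^\alpha$.

In Case 2, let there be $b$ parts, $n_s$ of them of size $s$, and let $x$ be the largest size. Then $2\le x\le n-1$ and $b\le n-x+1$. By convexity, the recursive calls cost at most
$$b^\alpha+\sum_s n_s^2s^\alpha\le n^2(b^{\alpha-2}+x^{\alpha-2})\le n^2\big((n-1)^{\alpha-2}+2^{\alpha-2}\big)\le n^\alpha-\tfrac12n^{\alpha-1}.$$
The remaining work is $n^{O(L)}\le\frac12n^{\alpha-1}$. This proves Theorem 1, given Theorem 4.

## 4. Closure and independence

**For the rest of the paper, assume the hypotheses of Theorem 4, and assume that no base has closure $V$.** We derive a contradiction.

There are fewer than $R$ off-diagonal classes over $\emptyset$. Each has fewer than $R$ components. By Lemma 2(d) each is connected, and by regularity it is strongly connected. Write $\|\cdot\|_{\rm op}$ and $\|\cdot\|_{\rm F}$ for the operator and Frobenius norms.

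**Lemma 6.** There is a real matrix $g$ on $V$, definable over $\emptyset$ and with zero diagonal, such that
$$\mathbb E_x\,g(x,z)^2=1\ \text{ for all }z,\qquad |g(x,z)|\le\sqrt R,\qquad \|g\|_{\rm op}^2\le2n^{7/4}.$$

*Proof.* Suppose first that $\mathbb R^V$ has an $n^{1/4}$-small subspace over $\emptyset$. Since all off-diagonal classes are connected, Lemma 3 gives a definable projection $M$ of rank $f\in(n^{1/4},n^{1/2}]$. Its diagonal is constant. Take $g_0=M-(f/n)I$. Then $\|g_0\|_{\rm op}\le1$ and $\|g_0\|_{\rm F}^2=f(1-f/n)$.

Otherwise take $g_0=A$. As $A\mathbf 1=0$, the top eigenspace of $A^{\mathsf T}A$ is orthogonal to $\mathbf 1$. Its dimension therefore exceeds $n^{1/4}-1$.

In both cases $\|g_0\|_{\rm op}^2\le2n^{-1/4}\|g_0\|_{\rm F}^2$. Rescale so that $\|g\|_{\rm F}=n$. The column norms are equal by definability. Every off-diagonal class has more than $n^2/R$ pairs, so $g^2\le R$. ∎

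**Lemma 7.** Every base $B$ satisfies $|\operatorname{cl}(B)|\le n^{4/5}$.

*Proof.* Put $Y=\operatorname{cl}(B)$ and $Z=V\setminus Y$. Then $Z$ is a nonempty union of fewer than $R$ large classes. Each row of the submatrix $g[Y,Z]$ is constant on these classes. So this submatrix has rank less than $R$, and
$$\|g[Y,Z]\|_{\rm F}^2\le2Rn^{7/4}.$$

Choose an off-diagonal class $E$ over $\emptyset$ on which $|g|\ge1$. Directed distance in $E$ is definable, so $E$ has diameter less than $R$. For every ordered pair of vertices, spread one unit of flow equally over the shortest $E$-paths from the first to the second. The load on an arc is definable. It is therefore constant on $E$, and at most $n^2R/|E|\le R^2$.

It follows that at least $|Y||Z|/R^2$ arcs of $E$ go from $Y$ to $Z$. As $|Z|>n/R$, we get $|Y|\le2R^4n^{3/4}\le n^{4/5}$. ∎

**Lemma 8.**

(a) If $u\in\operatorname{cl}(B)$, then $\operatorname{cl}(Bu)=\operatorname{cl}(B)$.

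(b) If $u,v\notin\operatorname{cl}(B)$ and $v\in\operatorname{cl}(Bu)$, then $u\in\operatorname{cl}(Bv)$.

*Proof.* In (a), the set $\operatorname{cl}(Bu)$ is definable over $B$ and has at most $D$ elements. Apply Lemma 2(d).

In (b), the biregular relation $[uv]_B\subseteq[u]_B\times[v]_B$ has outdegree at most $n^{4/5}$, by Lemmas 2(b) and 7. Its indegree is thus at most $Rn^{4/5}\le D$. The set of in-neighbours of $v$ is definable over $Bv$, so it lies in $\operatorname{cl}(Bv)$. ∎

A tuple $(z_1,\dots,z_s)$ is *independent over $B$* if $z_i\notin\operatorname{cl}(Bz_1\cdots z_{i-1})$ for all $i$. This property is definable over $B$, and it passes to subtuples and smaller bases. By Lemma 8(b), it is invariant under adjacent transpositions, hence under all reorderings. In particular:

**(I1)** If $w$ is independent over $B$ and $v$ is independent over $Bw$, then $w$ is independent over $Bv$.

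We also have an extension property.

**(I2)** If $v$ is independent over $Bw$ and $\gamma$ is any tuple, then some $v'$ with $wv'\sim_Bwv$ is independent over $Bw\gamma$.

Indeed, choose the entries of $v'$ in turn. Each has more than $D$ admissible values, of which at most $n^{4/5}$ lie in the closure to be avoided.

## 5. There are no small definable subspaces

Put $F=R^{50}$.

**Lemma 9.** If $|B|<K$, no definable equivalence relation on a large class over $B$ has between 2 and $F$ parts.

*Proof.* A part would have more than $D/F>n^{4/5}$ elements, so it would contain an independent pair. The class of this pair has outdegree greater than $D$, and is therefore connected by Lemma 2(d). But this class is contained in the equivalence relation. ∎

**Lemma 10.** Let $|B|<K$, and let $P$ be a large class over $B$ with an $F$-small subspace. Then some pair $(x,y)\in P\times P$, independent over $B$, satisfies $|[xy]_B|\le2^{-L}|P|^2$.

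*Proof.* By Lemmas 3 and 9, there is a definable subspace $U$ of dimension $f\in(F,F^2]$. Its projection has constant diagonal. Normalizing the columns gives unit vectors $e_x\in U$, for $x\in P$, with
$$\mathbb E_x\langle e_x,v\rangle^2=\|v\|^2/f\qquad(v\in U).$$
The Gram matrix $G(x,y)=\langle e_x,e_y\rangle$ is definable. Let $\theta$ be the maximum of $|G|$ on independent pairs. Let $\delta$ be the density in $P\times P$ of an independent class attaining it. We show that $\delta\le2^{-L}$.

Set
$$r=4L+5,\qquad j=r-1,\qquad N=rj,\qquad H=2^{\binom r2}.$$
Since $r\le5L$, we have $H^4\le F<f$ and $f^N\le2^{2500L^4}\le n^{1/6}$.

In each row of $G$, at most an $n^{-1/6}$ fraction of the pairs are not independent. As $\mathbb E\,G(x,y)^2=1/f$, it follows that $\theta\ge1/(2\sqrt f)\ge1/f$. Hence
$$\mathbb E_y|G(x,y)|^i\le\theta^i+n^{-1/6}\le2\theta^i\qquad(x\in P,\ 1\le i\le N).\tag{1}$$

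Consider the symmetric tensors $\tau_i=\mathbb E_x\,e_x^{\otimes i}$, with the Euclidean norm. By (1), $\|\tau_i\|^2\le2\theta^i$. The function $x\mapsto\langle e_x^{\otimes j},\tau_j\rangle=\mathbb E_yG(x,y)^j$ is definable, hence constant. Since $j$ is even,
$$\langle e_x^{\otimes j},\tau_j\rangle\ge\delta\theta^j\qquad(x\in P).\tag{2}$$
Let $\tau_j(v)$ be the contraction of one position of $\tau_j$ with $v\in U$. Using $|st|\le(s^2+t^2)/2$ and (1),
$$\|\tau_j(v)\|^2=\mathbb E_{x,y}\langle e_x,v\rangle\langle e_y,v\rangle G(x,y)^{j-1}\le\frac{2\theta^{j-1}}f\|v\|^2\le4\theta^jf^{-1/2}\|v\|^2.\tag{3}$$

We now construct many nearly orthogonal tensors that all correlate with $\tau_N$. Index $N$ tensor positions by the ordered pairs of distinct elements of $\{1,\dots,r\}$. For each unordered pair $\{s,t\}$, give one of the positions $(s,t),(t,s)$ to block $s$ and the other to block $t$. There are $H$ such assignments $\pi$, each with $r$ blocks of size $j$. Let $\sigma_\pi$ be the tensor product of $r$ copies of $\tau_j$, placed on these blocks. By (2),
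$$\langle\tau_N,\sigma_\pi\rangle\ge\delta^r\theta^N,\qquad\text{and}\qquad\|\sigma_\pi\|^2\le2^r\theta^N.$$

Suppose $\pi$ and $\pi'$ differ at $\{s,t\}$. Then block $s$ of $\pi$ and block $t$ of $\pi'$ share exactly one position. To evaluate $\langle\sigma_\pi,\sigma_{\pi'}\rangle$, first contract these two copies of $\tau_j$. By (3), the result has norm at most $2\theta^{j/2}f^{-1/4}\|\tau_j\|$. Then attach the other $2r-2$ copies one at a time, contracting all shared positions. By Cauchy–Schwarz, each multiplies the norm by at most $\|\tau_j\|$. Thus
$$|\langle\sigma_\pi,\sigma_{\pi'}\rangle|\le2^{r+1}\theta^Nf^{-1/4}\le2^{r+1}\theta^N/H.$$

So $\sigma=\sum_\pi\sigma_\pi$ satisfies $\|\sigma\|^2\le2^{r+2}H\theta^N$, and
$$H^2\delta^{2r}\theta^{2N}\le\langle\tau_N,\sigma\rangle^2\le2^{r+3}H\theta^{2N}.$$
This gives $\delta^{2r}\le2^{2r}/H$, that is, $\delta\le2^{1-(r-1)/4}=2^{-L}$. ∎

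**Proposition 11.** If $|B|\le K-L$, no large class over $B$ has an $F$-small subspace.

*Proof.* Suppose $P$ has such a subspace $U$, with projection $M$. Take $x,y$ from Lemma 10. The class $P'=[y]_{Bx}$ is large, and $|P'|\le2^{-L}|P|$.

The restriction of $U$ to $P'$ is the range of $M[P',P']$, so it is definable over $Bx$. We claim that it contains a nonconstant function. The relation "all functions in $U$ agree" is a definable equivalence relation on $P$ with at least two parts, all of equal size. If one part contained $P'$, there would be fewer than $R$ parts, contradicting Lemma 9.

So $P'$ again has an $F$-small subspace. After $L$ such steps we obtain a large class of size at most $2^{-L^2}n=D$, which is impossible. ∎

**Corollary 12.** Let $|B|\le K-L$ and let $Q$ be a large class over $B$. Let $X_w\subseteq Q$ be a family of sets definable over $B$, where $w$ ranges over a class of vertices or pairs over $B$. Then for every set $Y\subseteq Q$,
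$$\mathbb E_w\left(|X_w\cap Y|-\frac{|X_w||Y|}{|Q|}\right)^2\le\frac{n^2}F.$$

*Proof.* The matrix $W=\mathbb E_w\mathbf 1_{X_w}\mathbf 1_{X_w}^{\mathsf T}$ is definable and positive semidefinite. It has constant row sums and trace at most $n$. By Proposition 11, each of its eigenspaces within $\mathbf 1^\perp$ has dimension at least $F$. Its eigenvalues there are thus at most $n/F$. Evaluate its quadratic form at $\mathbf 1_Y-(|Y|/|Q|)\mathbf 1$. ∎

## 6. Saturated pairs

For a pair $(u,z)$ independent over $B$, define its *density*
$$\nu_B(u,z)=\frac{|[uz]_B|}{|[u]_B|\,|[z]_B|}.$$
All indegrees and outdegrees in $[uz]_B$ exceed $D$, so $\nu_B(u,z)>1/R$. For a relation $E$, write $E(u)=\{z:(u,z)\in E\}$.

**Lemma 13.** Let $|B|\le1900L$, let $(u,z)$ be independent over $B$, and put $E=[uz]_B$ and $\nu=\nu_B(u,z)$.

(a) For large sets $P'\subseteq[u]_B$ and $Q'\subseteq[z]_B$, the density of $E$ in $P'\times Q'$ lies between $(1-1/R)\nu$ and $(1+1/R)\nu$.

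(b) If $(u,z)$ is independent over $B'\supseteq B$, then $\nu_{B'}(u,z)\le(1+1/R)\nu$.

(c) $\nu>2^{-L-1}$.

*Proof.* Apply Corollary 12 to $X_w=E(w)$ and $Y=Q'$. By Cauchy–Schwarz, $|E\cap(P'\times Q')|$ differs from $\nu|P'||Q'|$ by at most $n^2/R^{25}$. Since $\nu|P'||Q'|\ge n^2/R^3$, this proves (a). Part (b) follows because $[uz]_{B'}\subseteq E\cap([u]_{B'}\times[z]_{B'})$.

For (c), put $B_0=B$. Given $B_i$, choose $v\in[u]_{B_iz}$ outside $\operatorname{cl}(B_iuz)$, and put $B_{i+1}=B_iv$. The pair $(u,z)$ stays independent by (I1). As $vz\sim_{B_i}uz$, part (b) gives
$$|[z]_{B_{i+1}}|\le\nu_{B_i}(u,z)\,|[z]_{B_i}|\le2\nu\,|[z]_{B_i}|.$$
Therefore $2^{-L^2}n<|[z]_{B_L}|\le(2\nu)^Ln$. ∎

Call an independent pair $(u,z)$ *saturated over $B$* if
$$\nu_{Bv}(u,z)>\tfrac23\,\nu_B(u,z)$$
for every tuple $v$ of length at most 50 that is independent over $Buz$. This condition is symmetric in $u$ and $z$. By Lemma 2(b), $\nu_{Bv}(u,z)$ is definable over $B$ as a function of $(v,u,z)$. So saturation depends only on the class $[uz]_B$.

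**Lemma 14.** Let $|B_0|\le5$, let $\gamma$ be a tuple of at most seven vertices, and select at most 18 pairs of its entries, each independent over $B_0$. There is a base $B\supseteq B_0$ with $|B|\le1850L$ such that:

- every selected pair is saturated over $B$;
- every subtuple of $\gamma$ that is independent over $B_0$ is independent over $B$.

*Proof.* Start with $B=B_0$. Suppose a selected pair is not saturated, as witnessed by $v$. By (I2), we may take $v$ independent over $B\gamma$. Replace $B$ by $Bv$. Independence of subtuples is preserved by (I1).

By Lemma 13(b), this step multiplies the product of the selected densities by at most $\frac23(1+1/R)^{17}<2^{-1/2}$. By Lemma 13(c), the product exceeds $2^{-18(L+1)}$ as long as $|B|\le1900L$. So the process stops within $36(L+1)$ steps, with $|B|\le5+1800(L+1)\le1850L$. ∎

**Lemma 15.** Let $|B|\le1850L$ and let $E$ be a saturated class over $B$. Let $v$ be a possibly empty tuple, independent over $B$, and put $B'=Bv$.

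(a) Suppose $v$ has length at most 50, and let $P,Q$ be large classes over $B'$. Then the pairs of $E\cap(P\times Q)$ that are independent over $B'$ form at most one class over $B'$.

(b) Suppose $v$ has length at most 1, and $(u,z)\in E$ is independent over $B'$. If $uz\sim_{B'}uz^*$, then $z\sim_{B'u}z^*$.

*Proof.* (a) Let $\nu$ be the density of $E$ over $B$. By saturation, each such class has density greater than $\frac23\nu$ in $P\times Q$. Two of them would contradict Lemma 13(a).

(b) Put $E'=[uz]_{B'}$, $P=[u]_{B'}$ and $Q=[z]_{B'}$. For each $p\in P$, the set $E'(p)$ is a union of large classes over $B'p$. Suppose the claim fails. Then $E'(u)$ contains at least two such classes. By definability, so does every $E'(p)$.

Fix $t\in Q$ and a large class $Y\subseteq Q$ over $B't$. Call $(p,q)\in E'$ *bad* if $|[q]_{B'p}\cap Y|<n/(2R^2)$. Apply Corollary 12 to $X_{(p,q)}=[q]_{B'p}$. Since $|X_{(p,q)}||Y|/|Q|>n/R^2$, at most a $4R^4/F$ fraction of $E'$ is bad.

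If $p$ is the first entry of one bad pair, it is the first entry of more than $D$ bad pairs. So such vertices $p$ form at most a $4R^5/F<1/R$ fraction of $P$. More than $D$ vertices $p$ satisfy $(p,t)\in E'$. Fix one of them that is not the first entry of any bad pair.

We can now choose
$$q_1\in Y\cap[t]_{B'p},\qquad q_2\in Y\cap\big(E'(p)\setminus[t]_{B'p}\big),$$
both outside $\operatorname{cl}(B'tp)$. The pairs $(p,q_1)$ and $(p,q_2)$ lie in $E$ and are independent over $B't$. Part (a), applied to $vt$, gives $pq_1\sim_{B't}pq_2$. But the relation $q\sim_{B'p}t$ in $(p,q)$ is definable over $B't$ and distinguishes these pairs. This is a contradiction. ∎

**Corollary 16.** Let $|B|\le1850L$, and let $(a_1,a_2,z)$ and $(a_1,a_2,z^*)$ be independent over $B$. Suppose that, for $i=1,2$, the pairs $a_iz$ and $a_iz^*$ lie in the same saturated class over $B$. Then $z\sim_{Ba_1a_2}z^*$.

*Proof.* Lemma 15(b) with $v$ empty gives $z\sim_{Ba_1}z^*$. Lemma 15(a) with $v=a_1$ then gives $a_2z\sim_{Ba_1}a_2z^*$. Finally, apply Lemma 15(b) with $v=a_1$. ∎

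## 7. Short dependencies contradict antisymmetry

A *circuit over $B$* is a triple that is not independent over $B$, although each of its three pairs is. Each entry of a circuit lies in the closure of $B$ together with the other two.

**Proposition 17.** There is no circuit over a base of size at most 5.

*Proof.* Suppose $(x,a_1^1,a_2^1)$ is a circuit over $B_0$, with $|B_0|\le5$. Write $a^1=(a_1^1,a_2^1)$.

*Step 1: three circuits through $x$.* For $t=2,3$, choose a pair $a^t\in[a^1]_{B_0x}$ with both entries outside $\operatorname{cl}(B_0xa^1\cdots a^{t-1})$. This is possible because each entry of a uniformly random pair in that class is uniform on a large set. Each $xa^t$ is a circuit over $B_0$.

For $s\ne t$, every triple $(a_1^s,a_2^s,a_j^t)$ is independent over $B_0$. This is immediate for $s<t$. For $s>t$, the triple $(x,a_j^t,a_1^s)$ is independent, so Lemma 8 gives
$$a_j^t\notin\operatorname{cl}(B_0xa_1^s)=\operatorname{cl}(B_0xa_1^sa_2^s).$$

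Apply Lemma 14 to $\gamma=xa^1a^2a^3$. Select the six pairs $(a_i^s,x)$ and the twelve pairs $(a_i^s,a_j^t)$ with $s<t$. Over the resulting base $B$, these pairs are saturated, the triples above remain independent, and each $xa^s$ remains a circuit.

*Step 2: the sign of a circuit.* Let $(p,c_1,c_2)$ be a circuit over $B$ with both pairs $c_ip$ saturated. Call a vertex $y$ a *shadow* of this circuit if
$$y\notin\operatorname{cl}(Bc_1c_2)\qquad\text{and}\qquad c_iy\sim_Bc_ip\quad(i=1,2).$$
By Corollary 16, all shadows lie in one class over $Bc_1c_2$. Since $p\in\operatorname{cl}(Bc_1c_2)$, the value $A(p,y)$ is nonzero and the same for all shadows $y$. Call it the *sign* of the circuit, and let the sign be 0 if there is no shadow. The sign is definable over $B$.

Let $\varepsilon_s$ be the sign of $xa^s$. We show that
$$\varepsilon_s=-\varepsilon_t\ne0\qquad(s\ne t).\tag{4}$$
This is impossible for three signs, so it will finish the proof.

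*Step 3: proof of (4).* Write $a=a^s$, $b=a^t$ and $B^+=Bxb$. Since $\operatorname{cl}(B^+)=\operatorname{cl}(Bb)$, both classes $[a_i]_{B^+}$ are large. By Lemma 13(a), their product contains at least $n^2/(2R^3)$ pairs from $[a]_B$. At most $n^{9/5}$ of these fail to be independent over $B^+$. Choose an independent one, $a'=(a_1',a_2')$. Then
$$a_i'x\sim_Ba_ix,\qquad a_i'b_j\sim_Ba_ib_j,\qquad x,b_1,b_2\notin\operatorname{cl}(Ba').$$

Since $a'\sim_Ba$, there is $y$ with $ya'\sim_Bxa$. The circuit $ya'$ has sign $\varepsilon_s$. The vertex $x$ is a shadow of it, because $a_i'x\sim_Ba_ix\sim_Ba_i'y$. Hence
$$\varepsilon_s=A(y,x)\neq 0.$$

We claim that, conversely, $y$ is a shadow of $xb$. For $j\in\{1,2\}$, choose $b^*$ with $ya'b^*\sim_Bxab_j$. Both $a'b^*$ and $a'b_j$ are independent over $B$, and
$$a_i'b^*\sim_Ba_ib_j\sim_Ba_i'b_j\qquad(i=1,2).$$
These classes are saturated, so $b^*\sim_{Ba'}b_j$ by Corollary 16. Since $y\in\operatorname{cl}(Ba')$, we obtain
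$$yb_j\sim_Byb^*\sim_Bxb_j.$$
Also $y\notin\operatorname{cl}(B^+)$. Otherwise Lemma 8(a) would give $a_2'\in\operatorname{cl}(Bya_1')\subseteq\operatorname{cl}(B^+a_1')$, contrary to the choice of $a'$.

Thus $y$ is a shadow of $xb$, and $\varepsilon_t=A(x,y)=-\varepsilon_s$. This proves (4). ∎

**Corollary 18.** Every tuple of at most eight distinct vertices is independent over $\emptyset$.

*Proof.* We have $\operatorname{cl}(\emptyset)=\emptyset$. If $v\in\operatorname{cl}(\{u\})$ and $v\ne u$, then Lemma 2(b) puts all outneighbours of $u$ in $[uv]_\emptyset$ into $\operatorname{cl}(\{u\})$. This contradicts Lemma 7. So a minimal dependent set has at least three elements. Any three of them form a circuit over the others, and Proposition 17 applies. ∎

## 8. Fluctuations split a saturated class

We complete the proof by showing that Corollary 18 is incompatible with Lemma 15(a). Expectations in this section are over independent uniform vertices of $V$. Let $g$ be the matrix from Lemma 6. For every function $h:V\to\mathbb R$,
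$$\mathbb E_x\big(\mathbb E_z\,g(x,z)h(z)\big)^2\le2n^{-1/4}\|h\|_\infty^2,\tag{5}$$
and the same holds for the transpose of $g$.

For $s\le8$, put
$$\kappa(z_1,\dots,z_s)=\mathbb E_v\prod_{i=1}^sg(v,z_i).$$
Then $|\kappa|\le R^4$ and $\kappa(z,z)=1$. Suppose some entry $z_i$ occurs only once. By Corollary 18, its class over the other entries is large, and $\kappa$ is constant as $z_i$ ranges over that class. So (5) gives $\kappa^2\le2R^8n^{-1/4}$, and therefore
$$|\kappa(z_1,\dots,z_s)|^{50}\le n^{-5}\qquad\text{if some entry occurs only once.}\tag{6}$$

For $a\in V^{50}$, define
$$\psi_a(x,y)=\frac1{\sqrt n}\sum_z g(x,z)\,g(y,z)\prod_{i=1}^{50}g(a_i,z).$$
This function is definable over every base containing the entries of $a$. Its moments are
$$\mathbb E_a\prod_{i=1}^s\psi_a(x_i,y_i)=n^{-s/2}\sum_{z_1,\dots,z_s}\kappa(z_1,\dots,z_s)^{50}\prod_{i=1}^sg(x_i,z_i)g(y_i,z_i).\tag{7}$$
For $s\le8$, the terms covered by (6) contribute at most $R^8/n$ in total. There are $O(n^{s/2})$ other terms. Taking $s=8$ and $s=2$, we get, for all $x,y$,
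$$\mathbb E_a\psi_a(x,y)^8\le R^{O(1)},\qquad \mathbb E_a\psi_a(x,y)^2=\rho(x,y)+o(1),\tag{8}$$
where $\rho(x,y)=\mathbb E_z\,g(x,z)^2g(y,z)^2$.

Next we claim that
$$\mathbb E_{x,x',y,y'}\Big|\mathbb E_a\,\psi_a(x,y)\psi_a(x,y')\psi_a(x',y)\psi_a(x',y')\Big|\le R^{O(1)}n^{-1/8}.\tag{9}$$
Take $s=4$ in (7). Up to an error $R^{O(1)}/n$, the right side is a sum over the three pairings of $z_1,\dots,z_4$. Each pairing contributes an average over two common values $z,w$.

In each pairing, at least one of the variables $x,x',y,y'$ occurs in exactly one factor of the form $g(\cdot,z)$. Say it is $x$. Fix $w$ and the other three variables, and bound the factors $g(\cdot,w)$ by $R^2$ in total. What remains is $|\mathbb E_z\,g(x,z)h(z)|$, where $h$ does not depend on $x$ and $\|h\|_\infty\le R^{O(1)}$. Averaging over $x$ and applying (5) proves (9).

**Choosing a saturated class.** The function $\rho$ has mean 1 and is bounded by $R^2$. So $\rho(x_0,y_0)\ge\frac12$ for some $x_0\ne y_0$. By Lemma 14, there is a base $B$ with $|B|\le1850L$ over which $E=[x_0y_0]_B$ is saturated. We have $|E|>D^2$. Since $\rho$ is definable over $\emptyset$, it is at least $\frac12$ throughout $E$.

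Put $\Phi_a=\psi_a\mathbf 1_E$. Let $\Psi_a(x,y)$ equal $\Phi_a(x,y)$ if $axy$ is independent over $B$, and 0 otherwise. By Lemma 7, independence fails with probability at most $52n^{-1/5}$. So (8) and Cauchy–Schwarz give
$$\big(\mathbb E_{a,x,y}|\Phi_a-\Psi_a|^4\big)^{1/4}\le R^{O(1)}n^{-1/40}.\tag{10}$$
Also by (8), $\mathbb E_{a,x,y}\Phi_a^2\ge1/(3R^2)$. Hence
$$\big(\mathbb E_{a,x,y}\Psi_a^2\big)^{1/2}\ge\frac1{2R}.\tag{11}$$

For a matrix $M$ on $V$, let
$$\|M\|_\square^4=\mathbb E_{x,x',y,y'}\,M(x,y)M(x,y')M(x',y)M(x',y').$$
The norm $\|M\|_\square$ is the Schatten 4-norm divided by $n$, so $\|M\|_\square\ge\|M\|_{\rm op}/n$.

**Upper bound.** The set $E$ does not depend on $a$. So (9) gives $\mathbb E_a\|\Phi_a\|_\square^4\le R^{O(1)}n^{-1/8}$. By Hölder's inequality, $\|M\|_\square^4\le\mathbb E_{x,y}M(x,y)^4$. With (10) and the triangle inequality, this yields
$$\big(\mathbb E_a\|\Psi_a\|_\square^4\big)^{1/4}\le R^{O(1)}n^{-1/40}.\tag{12}$$

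**Lower bound.** Fix $a$ with $\Psi_a\neq0$, and choose $(x,y)$ maximizing $|\Psi_a|$. Put $P=[x]_{Ba}$ and $Q=[y]_{Ba}$. By Lemma 15(a), the support of $\Psi_a$ inside $P\times Q$ is the single class $[xy]_{Ba}$. This class has more than $D^2$ pairs, and $\Psi_a$ is constant on it. Therefore
$$\|\Psi_a\|_\square\ge\frac{|\mathbf 1_P^{\mathsf T}\Psi_a\mathbf 1_Q|}{n^2}\ge\frac{\max|\Psi_a|}{R^2}.$$
Together with (11), this gives
$$\big(\mathbb E_a\|\Psi_a\|_\square^4\big)^{1/4}\ge\frac1{2R^3}.$$

Since $R=n^{o(1)}$, this contradicts (12). Theorem 4 follows, and with it Theorem 1. ∎
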